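\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\g}{\mathfrak g}
\newcommand{\bP}{\mathbf P}
\newcommand{\NN}{\mathbb N}
\newcommand{\UU}{\mathbb U}
\newcommand{\EE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\Cs}{\mathsf C}
\newcommand{\f}{\mathsf f}
\newcommand{\n}{\mathsf n}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Quantum groups and their crystal limits]{Compact semisimple quantum groups are isomorphic to their crystal limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a compact semisimple Lie group. Matassa and Yuncken showed that the $C^*$-algebras $C(K_q)$ have a limit at $q=0$ which is a higher-rank graph algebra, and left open whether this limit is isomorphic to $C(K_q)$. We prove that it is, for every $K$ and every $q\ne1$. More precisely, the continuous field over $[0,1)$ is trivial, equivariantly for the left and right actions of the maximal torus, and the same holds for every homogeneous space with Poisson--Lie stabilizer. The proof rests on a Lipschitz estimate in $q$ for matrices of coefficients which is uniform in the highest weight. We also show that the trivializations cannot be made compatible with one another: for simple $K$, the inclusion into $C(K_q)$ of the algebra of the canonical torus bundle over a partial flag variety determines $q$.
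\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The crystal limit and the quantum group}

Let $K$ be a compact, connected, simply connected semisimple Lie group of rank $r$, with maximal torus $T$ and complexified Lie algebra $\g$. Soibelman's representations $\pi_q$ place all the algebras $C(K_q)$, $0<q<1$, on one Hilbert space. Matassa and Yuncken \cite{MY} proved that suitably normalized matrix coefficients converge in norm as $q\to0$, and that the limits generate the $C^*$-algebra of an $r$-graph $\Lambda_\g$ built from crystals. Sims and Yuncken \cite{SY} have since given a groupoid model for this algebra $C(K_0)$.

These results describe a boundary fibre of a continuous field. Whether they describe the quantum group itself, that is, whether $C(K_0)\cong C(K_q)$, was left open in \cite[Remark 1.7]{MY}. Isomorphisms with the limit are known for $SU(2)$, spheres and projective spaces by Hong and Szyma\'nski \cite{HS}, for $SU(3)$ by Giselsson \cite{Gis3}, and for the Stiefel manifolds $SO(2n+1)/SO(2n-1)$ by Biswas, Deshpande and Saurabh \cite{BDS}.

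Away from $q=0$, Giselsson \cite{Gis}, extending work of Nagy \cite{Nagy}, proved that the algebras $C(K_q)$ are mutually isomorphic, equivariantly for right translations by $T$. Quantum flag manifolds are independent of $q$ and are amplified graph algebras, by work of Brzezi\'nski, Kr\"ahmer, \'O Buachalla and Strung; see the account in \cite{DZ}. For other homogeneous spaces, independence of $q$ appears to be known only in particular families.

We answer the question for all $K$, and treat the homogeneous spaces at the same time. None of the isomorphism theorems just listed is used.

\subsection{Statement of main results}

The group $T\times T$ acts on $C(K_q)$ by left and right translations. It acts on $C^*(\Lambda_\g)$ by giving bidegree $(-\operatorname{wt}b,-\lambda)$ to the generator of a path $(v,b)$ with $b$ in the crystal $\mathcal B(\lambda)$.

\begin{theorem}\label{thm:main}
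There are $T\times T$-equivariant isomorphisms
\[
\theta_q:C^*(\Lambda_\g)\longrightarrow C(K_q),\qquad 0\le q<1,
\]
such that $\theta_0$ is the isomorphism of \cite{MY} and $q\mapsto\theta_q(x)$ is norm continuous in the Soibelman representation for every $x$. In particular, the continuous field $(C(K_q))_{q\in[0,1)}$ is trivial.
\end{theorem}

Since $K_q\cong K_{1/q}$, we get $C(K_q)\cong C^*(\Lambda_\g)$ for every $q\neq1$. The excluded fibre is commutative. By \cite{SY}, $C(K_q)$ is also the $C^*$-algebra of the crystal groupoid.

Let $S$ be a proper subset of the simple roots, and let $Y_S=K/K_S^0$ be the canonical torus bundle over the corresponding flag variety. Write $\bP_S$ for the lattice spanned by the fundamental weights $\varpi_i$, $i\notin S$. For a subgroup $L\subseteq\bP_S$, let $C(Y_{S,L,q})$ be the closed span of the elements of $C(Y_{S,q})$ whose degree for right translations lies in $L$. These are the homogeneous spaces with Poisson--Lie stabilizers of \cite{NT}. The case $L=0$ gives the flag varieties. The case $S=\emptyset$, with $L$ containing the roots, gives the groups which are not simply connected.

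\begin{theorem}\label{thm:homogeneous}
For all $S$ and $L$, the field $(C(Y_{S,L,q}))_{q\in[0,1)}$ is $T\times T$-equivariantly trivial. If $L$ contains a weight $\sum_{i\notin S}n_i\varpi_i$ with all $n_i>0$, then its fibres are isomorphic to $C^*(\Lambda_{\g,\Cs})$ for a basis $\Cs$ of $L$ consisting of dominant weights. In particular, $C(K_q)$ is the $C^*$-algebra of an $r$-graph for every compact connected semisimple group of rank $r$.
\end{theorem}

Both theorems come from a uniform version of the crystal limit. Let $u^\lambda_q$ be the unitary matrix of coefficients of the simple module $V(\lambda)$. Let $d$ be the Kadison--Kastler distance between subalgebras, that is, the Hausdorff distance between their unit balls.

\begin{theorem}\label{thm:uniform}
The modules $V(\lambda)$ have orthonormal weight bases, depending on $q\in(0,1)$, with the following property. For each $q_0<1$ there is a constant $C$ such that, for all dominant $\lambda$ and all $q,q'\in(0,q_0]$,
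\begin{equation}\label{eq:uniform}
\big\|(\id\otimes\pi_q)(u_q^\lambda)-(\id\otimes\pi_{q'})(u_{q'}^\lambda)\big\|\le C|q-q'|.
\end{equation}
Moreover $d(C(Y_{S,q}),C(Y_{S,q'}))\le2C|q-q'|$ for all $S$ and all $q,q'\in[0,q_0]$.
\end{theorem}

At $q=0$, the isomorphism of \cite{MY} restricts to all the subalgebras $C(Y_{S,0})$ at once. The natural strengthening of Theorems~\ref{thm:main} and~\ref{thm:homogeneous} would be a single $\theta_q$ with the same property. This is false, even for one $S$ and without equivariance.

\begin{theorem}\label{thm:rigid}
Let $K$ be simple, and let $S$ be a non-empty proper set of simple roots. Let $q,q'\in[0,1)$. If an isomorphism $C(K_q)\to C(K_{q'})$ maps $C(Y_{S,q})$ onto $C(Y_{S,q'})$, then $q=q'$.
\end{theorem}

For example, neither $C(S^5_q)$ nor $C(SU_q(3))$ depends on $q$, but the inclusion of the first in the second determines $q$. For rigidity of the polynomial algebras, see \cite{Yun}.

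\subsection{Structure of the paper}

Section~\ref{sec:background} fixes notation. In Section~\ref{sec:estimate} we prove \eqref{eq:uniform}. The idea is that, in a vector of the Cartan component of $V^{\otimes n}$, all but boundedly many neighbouring factors are on average the same extremal vector, and long runs of such factors contribute only a bounded amount to the derivative in $q$. Section~\ref{sec:distance} turns this into the distance estimate. Section~\ref{sec:perturbation} proves an equivariant form of the theorem of Christensen, Sinclair, Smith, White and Winter \cite{CSSWW} on close nuclear $C^*$-algebras. Theorems~\ref{thm:main} and~\ref{thm:homogeneous} follow in Section~\ref{sec:iso}. The isomorphisms come from an intertwining argument, so we obtain no closed formula for them. In Section~\ref{sec:further} we classify the irreducible representations of $C(K_0)$ and prove Theorem~\ref{thm:rigid}.

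\section{Background material}\label{sec:background}

\subsection{Quantized coordinate rings}

Our conventions are those of \cite[\S\S2--4]{MY}. We write $\bP$, $\bP^+$ and $W$ for the weight lattice, the dominant weights and the Weyl group, and $\rho=\sum_i\varpi_i$. Short roots have square length $2$, and $q_i=q^{(\alpha_i,\alpha_i)/2}\le q$.

Let $0<q<1$. A finite-dimensional unitary $\mathcal U_q(\g)$-module $V$ has a unitary matrix of coefficients $u^V=(u_{ab})\in B(V)\otimes C(K_q)$, with $\Delta(u_{ab})=\sum_cu_{ac}\otimes u_{cb}$ and $u^{V\otimes V'}=u^V_{13}u^{V'}_{23}$. Let $v_\lambda\in V(\lambda)$ be a highest weight unit vector. The column
\[
\f_\lambda=u^\lambda(v_\lambda\otimes1)\in V(\lambda)\otimes C(K_q)
\]
satisfies $\f_\lambda^*\f_\lambda=1$. We denote its entries in an orthonormal weight basis by $f^\lambda_a$, the index $1$ corresponding to $v_\lambda$. We have $f_1^\lambda f_1^\mu=f_1^{\lambda+\mu}$ and, by \cite[Proposition 5.9]{MY} for the second formula,
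\begin{equation}\label{eq:products}
f^\lambda_af^\mu_b\in\operatorname{span}\{f_c^{\lambda+\mu}\},\qquad
f^\lambda_af^{\mu*}_b\in\operatorname{span}\{f_c^{\mu*}f_d^\lambda\}.
\end{equation}
The Haar state $h$ is faithful on $C(K_q)$. The orthogonality relations and the formula for quantum dimensions give
\begin{equation}\label{eq:haar}
h(f_a^\lambda f_b^{\mu*})=\delta_{\lambda\mu}\delta_{ab}\,c_\lambda,\qquad
c_\lambda=\frac{q^{-2(\lambda,\rho)}}{\dim_qV(\lambda)}=\prod_{\alpha>0}\frac{1-q^{2(\rho,\alpha)}}{1-q^{2(\lambda+\rho,\alpha)}}.
\end{equation}
In particular $c_\lambda\ge(1-q^2)^l$, where $l$ is the number of positive roots.

The lower global basis of $V(\lambda)$ specializes to a basis for every $q\in(0,1)$. Its Gram matrix is real, rational in $q$, regular and positive definite on $[0,1)$, and equal to the identity at $0$; see \cite{HK} and \cite[Lemma 2.4]{MY}. Applying the inverse square root of this matrix, we obtain an orthonormal weight basis indexed by $\mathcal B(\lambda)$, which we call the \emph{standard basis}. It identifies $V(\lambda)$ with a Hilbert space independent of $q$.

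\subsection{The Soibelman representation}

Let $\cT$ be the Toeplitz algebra on $\ell^2=\ell^2(\NN)$. We write $\mathsf s$ for the right shift, $\n$ for the number operator $e_n\mapsto ne_n$, and $\epsilon$ for the character of $\cT$ with $\epsilon(\mathsf s)=1$. The basic representation of $C(SU_q(2))$ sends the matrix of coefficients of the two-dimensional module to the unitary
\begin{equation}\label{eq:su2}
\begin{aligned}
v_0\otimes e_n&\longmapsto\sqrt{1-q^{2n}}\;v_0\otimes e_{n-1}+q^n\,v_1\otimes e_n,\\
v_1\otimes e_n&\longmapsto\sqrt{1-q^{2n+2}}\;v_1\otimes e_{n+1}-q^{n+1}\,v_0\otimes e_n.
\end{aligned}
\end{equation}
Restricting $u^V$ to the $i$th copy of $SU_{q_i}(2)$ and applying this representation gives a unitary $U_i=U_i^V(q)\in B(V)\otimes\cT$, with $(\id\otimes\epsilon)(U_i)=1$. Let $U_T\in B(V)\otimes C(T)$ act on the weight space $V_\nu$ by the character $z^\nu$.

Fix a reduced word $w_0=s_{i_1}\cdots s_{i_l}$ for the longest element, and put
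\[
\cD=\cT^{\otimes l}\otimes C(T).
\]
The Soibelman representation $\pi_q:C(K_q)\to\cD$ is given by
\begin{equation}\label{eq:soib}
(\id\otimes\pi_q)(u^V)=U_{i_1}\cdots U_{i_l}U_T,
\end{equation}
where $U_{i_j}$ acts on $V$ and on the $j$th copy of $\ell^2$. It is faithful \cite{Soi,NT}, and we regard $C(K_q)$ as a subalgebra of $\cD$. Since $\cD$ is separable and of type I, so are all its $C^*$-subalgebras. In particular they are nuclear.

\subsection{The crystal limit}

In the standard bases, $\f_\lambda(q)$ is norm continuous in $q$ and has a limit $\f_\lambda(0)$, and \eqref{eq:products} still holds at $q=0$ \cite[Theorems 4.6 and 5.11]{MY}. Let $\Cs=(\vartheta_1,\dots,\vartheta_N)$ be linearly independent dominant weights. For $0\le q<1$ put
\[
A_q^\Cs=C^*(f_a^\lambda(q):\lambda\in\NN\Cs)=\overline{\operatorname{span}}\{f_a^{\lambda*}f_b^\mu:\lambda,\mu\in\NN\Cs\}\subseteq\cD .
\]
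For $\Cs=(\varpi_i)_{i\notin S}$ this algebra is $C(Y_{S,q})$, by \cite[Theorem 4.1]{Sto} when $q>0$ and by definition when $q=0$. For $S=\emptyset$ it is $C(K_q)$.

We use the main theorem of Matassa and Yuncken in the following form. Let $\Lambda_{\g,\Cs}$ be the $N$-graph of \cite[Theorem 7.8]{MY}, and for a vertex $v=(b_1,\dots,b_N)$ let $P_v=\prod_jf_{b_j}^*f_{b_j}\in A_0^\Cs$. Then
\begin{equation}\label{eq:MY}
C^*(\Lambda_{\g,\Cs})\longrightarrow A_0^\Cs,\qquad s_{(v,b)}\longmapsto f_b^*P_v,
\end{equation}
is an isomorphism. This is \cite[Theorems 9.3 and 9.4]{MY}. It is stated there for particular families $\Cs$, but the graph relations and surjectivity \cite[\S8]{MY} and the non-vanishing of $P_v$ \cite[Corollary 9.2]{MY} are proved for arbitrary $\Cs$. Injectivity then follows from the gauge-invariant uniqueness theorem \cite{KP}.

For a compact interval $I\subset[0,1)$, the algebra of continuous sections is
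\[
\mathcal A_I^\Cs=\{x\in C(I,\cD):x(q)\in A_q^\Cs\text{ for all }q\}.
\]
It contains the functions $f^\lambda_a$. Hence evaluation at $q$ maps it onto $A_q^\Cs$, and maps its unit ball onto the unit ball.

\section{A uniform estimate for matrix coefficients}\label{sec:estimate}

Fix $q_0<1$ and $\kappa\in(0,1)$ with $\kappa^2>q_0$. A dot denotes the derivative in $q$. The letter $C$ denotes constants which may depend on $\g$, $q_0$, $\kappa$ and a fixed module $V$, but not on $q\in[0,q_0]$ or on the length of a tensor product.

\subsection{One tensor factor}

Fix $V=V(\lambda)$ with its standard basis and fix a simple root $\alpha_i$. Write $U=U_i^V(q)$ and $m(\nu)=\langle\nu,\alpha_i^\vee\rangle$. For $\mu\in W\lambda$ let $v_\mu$ be the basis vector of weight $\mu$, and let $p_\mu$ be the projection onto it. Define $U_\infty(v\otimes e_n)=v\otimes e_{n-m(\nu)}$ for $v\in V_\nu$, where $e_n=0$ for $n<0$.

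\begin{lemma}\label{lem:one}
The unitary $U$ extends to a norm-$C^1$ function on $[0,q_0]$ with the following properties.
\begin{enumerate}
\item[(a)] $U(V_\nu\otimes e_n)\subseteq\bigoplus_pV_{s_i\nu-p\alpha_i}\otimes e_{n+p}$.
\item[(b)] $\|(U-U_\infty)(v\otimes e_n)\|+\|\dot U(v\otimes e_n)\|\le C\kappa^{2n}\|v\|$.
\item[(c)] Let $\mu\in W\lambda$ and $m=m(\mu)$, and expand $U(v_\mu\otimes e_n)$ as in (a). If $m=0$, it equals $v_\mu\otimes e_n$. If $m>0$, only terms with $p\le0$ occur, and the term $p=0$ is $\pm q_i^{mn}v_{s_i\mu}\otimes e_n$. If $m<0$, only terms with $p\ge0$ occur, and the term $p=0$ is $\pm q_i^{|m|(n+1)}v_{s_i\mu}\otimes e_n$. The signs do not depend on $q$.
\item[(d)] At $q=0$, $U$ maps $V_\nu\otimes\ell^2$ into $\bigoplus_{k\ge0}V_{\nu-k\alpha_i}\otimes\ell^2$, and its compression to $v_\lambda\otimes\ell^2$ is $(\mathsf s^*)^{m(\lambda)}$.
\end{enumerate}
\end{lemma}

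\begin{proof}
It is enough to work near a point $q_*\in[0,q_0]$. We claim that $V$ then has an orthonormal weight basis made of strings $F_i^{(k)}u/\|F_i^{(k)}u\|$ with $E_iu=0$, related to the standard basis by a real analytic orthogonal matrix.

For $q_*>0$ this holds because $E_i$ has constant rank on each weight space. For $q_*=0$, the crystal lattice satisfies $\mathcal L=\bigoplus_kF_i^{(k)}(\mathcal L\cap\ker E_i)$ \cite[\S4.2]{HK}. Choose a basis of weight vectors of $\mathcal L\cap\ker E_i$, defined over $\mathbb Q$. Its Gram matrix is regular and positive definite at $0$, so it can be orthonormalized analytically. The resulting strings are orthogonal, and the norms of their vectors are analytic and non-zero at $0$. This proves the claim.

A string of length $m+1$ embeds in the $m$th tensor power of the two-dimensional module. The embedding is analytic, also at $0$, because $F_i^{(k)}v_0^{\otimes m}$ is a sum of basis tensors whose coefficients are non-negative powers of $q_i$, one of them equal to $1$. Thus $U$ is the compression of a direct sum of products of copies of \eqref{eq:su2}, with parameter $q_i$, by an analytic isometry. This isometry preserves $\mathfrak{sl}_2$-weights and acts trivially on $\ell^2$.

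Each copy of \eqref{eq:su2} either keeps its vector $v_0$ or $v_1$ and shifts $n$, or flips the vector and keeps $n$. In both cases the shift is minus the mean of the $\mathfrak{sl}_2$-weights before and after. This gives (a). The flip coefficients, and the deviations of the square roots from $1$, are $O(\kappa^{2n})$ together with their derivatives. Since the isometry intertwines the operators $U_\infty$, we get (b). An extremal vector lies at an end of a string, so it corresponds to $\pm v_0^{\otimes m}$ or $\pm v_1^{\otimes|m|}$, and $p=0$ means that every factor flips. This gives (c). Finally, the flip $v_1\mapsto v_0$ has coefficient zero at $q=0$, which gives (d).
\end{proof}

By (a), $U$ is banded: it changes $n$ by a bounded amount. We will use several times that a banded operator with uniformly bounded columns is bounded.

Let $\Omega$ be the projection onto the span of the vectors $v_\mu\otimes e_0$ with $m(\mu)>0$ and the vectors $v_\mu\otimes e_n$ with $m(\mu)=0$. Put
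\[
D=(1-\Omega)\kappa^{\n}.
\]
By (c), $U\Omega$ does not depend on $q$. So the skew-adjoint operator $U^*\dot U$ vanishes on the range of $\Omega$. By (b), $\kappa^{-\n}U^*\dot U\kappa^{-\n}$ is bounded. Therefore
\begin{equation}\label{eq:form}
|\langle U^*\dot U\zeta,\zeta\rangle|\le C\|D\zeta\|^2 .
\end{equation}

\subsection{Long tensor products}

Number the factors of $V^{\otimes n}$ from right to left, and let a superscript $(k)$ denote an operator acting on the $k$th factor and, where relevant, on $\ell^2$. Then
\[
\UU:=U_i^{V^{\otimes n}}=U^{(n)}\cdots U^{(1)}.
\]
Define
\[
\Pi_k=\sum_{\mu\in W\lambda}p_\mu^{(k)}p_\mu^{(k+1)},\qquad
\cN=\sum_{k=1}^{n-1}(1-\Pi_k),\qquad
\|\eta\|_\cN^2=\|\eta\|^2+\langle\cN\eta,\eta\rangle .
\]
Thus $\cN$ counts the neighbouring pairs which are not two copies of one extremal vector. It depends on neither $q$ nor $i$. The next proof is a discrete version of Kato's positive commutator argument \cite{Kato2}.

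\begin{proposition}\label{prop:chain}
For every $n$, every Hilbert space $\mathsf H$ and every $\eta\in V^{\otimes n}\otimes\ell^2\otimes\mathsf H$,
\[
|\langle\UU^*\dot\UU\eta,\eta\rangle|\le C\|\eta\|_\cN^2,\qquad
\|\UU\eta\|_\cN\le C\|\eta\|_\cN .
\]
\end{proposition}

\begin{proof}
Put $\eta_k=U^{(k)}\cdots U^{(1)}\eta$, so that $\eta_0=\eta$. Since $\Pi_k$ commutes with $U^{(j)}$ for $j\ne k,k+1$, we have
\begin{equation}\label{eq:defect}
\|(1-\Pi_k)\eta_{k-1}\|=\|(1-\Pi_k)\eta\|,\quad
\|(1-\Pi_k)\eta_{k+1}\|=\|(1-\Pi_k)\UU\eta\|.
\end{equation}
We first prove
\begin{equation}\label{eq:smooth}
\sum_{k=1}^n\|D^{(k)}\eta_{k-1}\|^2\le C\|\eta\|_\cN^2 .
\end{equation}
Consider the self-adjoint operators
\[
R=\sum_{\mu\in W\lambda}\operatorname{sgn}(m(\mu))\,p_\mu\otimes\kappa^{2\n},\qquad
Z_k=U^{(k)*}R^{(k+1)}U^{(k)}-R^{(k)} .
\]
As $\|R\|\le1$, telescoping gives
\begin{equation}\label{eq:telescope}
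\sum_{k=1}^{n-1}\langle Z_k\eta_{k-1},\eta_{k-1}\rangle
=\langle R^{(n)}\eta_{n-1},\eta_{n-1}\rangle-\langle R^{(1)}\eta,\eta\rangle\le2\|\eta\|^2 .
\end{equation}

By Lemma~\ref{lem:one}(a), the compression $\Pi_kZ_k\Pi_k$ is diagonal in the basis $v_\mu\otimes v_\mu\otimes e_j$ of the three factors on which it acts. Its entries are
\[
\operatorname{sgn}(m(\mu))\big(\|\kappa^\n U(v_\mu\otimes e_j)\|^2-\kappa^{2j}\big).
\]
Suppose $v_\mu\otimes e_j$ is orthogonal to the range of $\Omega$. By Lemma~\ref{lem:one}(c), $U$ moves $j$ only downwards if $m(\mu)>0$ and only upwards if $m(\mu)<0$, and the part which moves has squared norm at least $1-q_0^2$. So the entry is at least $c\kappa^{2j}$, where $c=(1-q_0^2)(1-\kappa^2)$. On the other hand, the same lemma shows that $Z_k\Pi_k\Omega^{(k)}=0$. Also $Z_k\kappa^{-\n}$ is bounded, because $U$ is banded. Since $\Pi_k$ commutes with $D^{(k)}$, we obtain
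\[
\langle Z_k\Pi_k\zeta,\Pi_k\zeta\rangle\ge c\|D^{(k)}\Pi_k\zeta\|^2,\qquad
\|Z_k\Pi_k\zeta\|\le C\|D^{(k)}\Pi_k\zeta\| .
\]
Writing $\zeta'=(1-\Pi_k)\zeta$, it follows that
\begin{align*}
\langle Z_k\zeta,\zeta\rangle
&\ge c\|D^{(k)}\Pi_k\zeta\|^2-2C\|D^{(k)}\Pi_k\zeta\|\,\|\zeta'\|-2\|\zeta'\|^2\\
&\ge\tfrac c2\|D^{(k)}\zeta\|^2-C'\|\zeta'\|^2 .
\end{align*}
Take $\zeta=\eta_{k-1}$ and sum over $k<n$. By \eqref{eq:defect} and \eqref{eq:telescope} this proves \eqref{eq:smooth}, the term $k=n$ being at most $\|\eta\|^2$.

The first assertion now follows from \eqref{eq:form}, because
\[
\langle\UU^*\dot\UU\eta,\eta\rangle=\sum_k\langle(U^*\dot U)^{(k)}\eta_{k-1},\eta_{k-1}\rangle .
\]

For the second, consider $X_k=(1-\Pi_k)U^{(k+1)}U^{(k)}\Pi_k$. Lemma~\ref{lem:one}(c) gives $X_k\Omega^{(k)}=0$. Replacing $U$ by $U_\infty$ in the definition of $X_k$ gives zero, so $X_k\kappa^{-\n}$ is bounded by Lemma~\ref{lem:one}(b). Hence $\|X_k\zeta\|\le C\|D^{(k)}\zeta\|$, and by \eqref{eq:defect}
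\[
\|(1-\Pi_k)\UU\eta\|\le\|(1-\Pi_k)\eta\|+C\|D^{(k)}\eta_{k-1}\| .
\]
Square, sum over $k$ and use \eqref{eq:smooth}.
\end{proof}

\subsection{The Cartan component}

Recall that the Cartan component of a tensor product of simple modules is the submodule generated by the product of the highest weight vectors.

\begin{corollary}\label{cor:cartan}
For $0<q\le q_0$, the compression of $\cN$ to the Cartan component $V(n\lambda)\subseteq V^{\otimes n}$ has norm at most $C$.
\end{corollary}

\begin{proof}
The vector $v_\lambda^{\otimes n}$ is killed by $\cN$. By \eqref{eq:soib} and $l$ applications of Proposition~\ref{prop:chain}, the column $\f_{n\lambda}=u^{V^{\otimes n}}(v_\lambda^{\otimes n}\otimes1)$ satisfies $\f_{n\lambda}^*(\cN\otimes1)\f_{n\lambda}\le C$.

Let $t$ be the largest eigenvalue of the compression, let $\xi\in V(n\lambda)$ be a unit eigenvector, and put $f=(\xi^*\otimes1)\f_{n\lambda}$. The compression is positive, so $tf^*f\le C$. But $\|f\|^2\ge h(ff^*)=c_{n\lambda}\ge(1-q_0^2)^l$ by \eqref{eq:haar}. Hence $t$ is bounded.
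\end{proof}

\begin{proof}[Proof of \eqref{eq:uniform}]
Let $\lambda=\sum_jn_j\varpi_j$ and $\mathcal V=\bigotimes_{j=1}^rV(\varpi_j)^{\otimes n_j}$. The standard bases make $\mathcal V$ a fixed Hilbert space. Let $P(q)$ be the projection onto its Cartan component. It commutes with the torus, and it is smooth on $(0,1)$ because its rank is constant.

We use Kato's parallel transport \cite{Kato1}. Let $J(\frac12)$ be the isometry $\mathbb C^{\dim V(\lambda)}\to\mathcal V$ given by an orthonormal weight basis of the range of $P(\frac12)$, and solve $\dot J=[\dot P,P]J$ on $(0,1)$. Then $J(q)$ is an isometry onto the range of $P(q)$, and $J^*\dot J=0$. Its columns form an orthonormal weight basis of $V(\lambda)$, in which the highest weight vector is constant. We call these the \emph{parallel bases}, and prove \eqref{eq:uniform} for them.

Fix $i$. The unitary $\UU=U_i^{\mathcal V}$ commutes with $P$, and in the parallel basis $U_i^{V(\lambda)}$ is $\widehat U=J^*\UU J$. From $\UU J=J\widehat U$, $J^*\UU=\widehat UJ^*$ and $J^*\dot J=0$ we get
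\[
\frac{d}{dq}\widehat U=J^*\dot\UU J=\widehat U\,J^*\UU^*\dot\UU J .
\]
Write $\UU=\UU_1\cdots\UU_r$ according to the $r$ blocks of $\mathcal V$, and let $\cN_j$ be the counting operator of the $j$th block. It commutes with $\UU_k$ for $k\ne j$. So the Leibniz rule and Proposition~\ref{prop:chain} give
\[
|\langle\UU^*\dot\UU\eta,\eta\rangle|\le C\sum_j\|\eta\|_{\cN_j}^2 .
\]
The range of $P$ lies in the tensor product of the Cartan components of the blocks. By Corollary~\ref{cor:cartan}, the right side is therefore at most $C\|\eta\|^2$ for $\eta\in\operatorname{ran}P\otimes\ell^2$. As $J^*\UU^*\dot\UU J$ is skew-adjoint, its norm is at most $C$. Only the fundamental modules have been used, so $C$ does not depend on $\lambda$.

Thus each factor $U_{i_j}$ of \eqref{eq:soib} is Lipschitz on $(0,q_0]$, uniformly in $\lambda$. The factor $U_T$ is constant.
\end{proof}

\section{The distance between the fibres}\label{sec:distance}

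Fix $\Cs$ and write $A_q=A_q^\Cs$. In this section the columns $\f_\lambda$ are written in the parallel bases, and $C$ is the constant of \eqref{eq:uniform}.

\subsection{A Berezin transform}

We approximate the identity of $A_q$ by maps built from the $\f_\lambda$. On the gauge-invariant part this is the Berezin transform for quantum homogeneous spaces; compare \cite{INT,Tom,Sain,BGN}. Averaging over boxes of weights takes care of the other degrees.

Let $0<q<1$. For $M\ge1$ put $\Sigma_M=\{\sum_jn_j\vartheta_j:M\le n_j<2M\}$ and $\mathcal F_M=\bigoplus_{\lambda\in\Sigma_M}V(\lambda)$. Define columns in $\mathcal F_M\otimes A_q$ by
\[
X_q=|\Sigma_M|^{-1/2}(\f_\lambda)_{\lambda\in\Sigma_M},\qquad
X'_q=(c_\lambda^{-1/2}\f_\lambda)_{\lambda\in\Sigma_M},
\]
and maps $\sigma_q:A_q\to B(\mathcal F_M)$ and $\beta_q:B(\mathcal F_M)\to A_q$ by
\[
\sigma_q(x)=(\id\otimes h)(X_q'xX_q'^*),\qquad \beta_q(y)=X_q^*(y\otimes1)X_q .
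\]
Both are unital and completely positive (ucp), the first by \eqref{eq:haar}.

\begin{lemma}\label{lem:berezin}
For every $x\in A_q$ we have $\beta_q\sigma_q(x)\to x$ as $M\to\infty$.
\end{lemma}

\begin{proof}
Invariance of $h$ and the identity $\sum_au_{a1}^*u_{ac}=\delta_{1c}$ give
\[
\sum_{a,b}f_a^{\lambda*}\,h(f^\lambda_axf_b^{\mu*})\,f_b^\mu
=(\id\otimes h)\big((1\otimes f_1^\lambda)\Delta(x)(1\otimes f_1^{\mu*})\big).
\]
Hence $\beta_q\sigma_q=(\id\otimes\omega_M)\Delta$, where $\omega_M$ is the vector state of
\[
\xi_M=|\Sigma_M|^{-1/2}\sum_{\lambda\in\Sigma_M}c_\lambda^{-1/2}f_1^{\lambda*}\in L^2(C(K_q),h).
\]
The vectors $c_\lambda^{-1/2}f_1^{\lambda*}$ are orthonormal. Fix $\mu\in\NN\Cs$. Each positive root $\alpha$ is either orthogonal to $\Cs$ or satisfies $(\lambda,\alpha)\ge M$ on $\Sigma_M$. So $c_{\lambda+\mu}/c_\lambda\to1$ uniformly for $\lambda\in\Sigma_M$, by \eqref{eq:haar}. Since $f_1^{\mu*}f_1^{\lambda*}=f_1^{(\lambda+\mu)*}$ and the $\Sigma_M$ are F\o lner sets, we get $\|f_1^{\mu*}\xi_M-\xi_M\|\to0$.

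As $\f_\mu$ is an isometry, this forces $\|f_a^\mu\xi_M-\delta_{a1}\xi_M\|\to0$ for all $a$. Thus $\omega_M(f_c^{\mu*}f_d^\nu)\to\delta_{c1}\delta_{d1}$ for $\mu,\nu\in\NN\Cs$. Finally $\Delta(f_a^{\mu*}f_b^\nu)=\sum_{c,d}u_{ac}^{\mu*}u_{bd}^\nu\otimes f_c^{\mu*}f_d^\nu$. So the claim holds for the elements $f_a^{\mu*}f_b^\nu$, whose span is dense.
\end{proof}

\subsection{The distance estimate}

The following proposition completes the proof of Theorem~\ref{thm:uniform}.

\begin{proposition}\label{prop:distance}
For $q,q'\in[0,q_0]$ we have $d(A_q,A_{q'})\le2C|q-q'|$.
\end{proposition}

\begin{proof}
First let $q,q'>0$. By \eqref{eq:uniform}, $\|X_q-X_{q'}\|\le C|q-q'|$ for every $M$, so $\|\beta_q-\beta_{q'}\|\le2C|q-q'|$. If $x$ is in the unit ball of $A_q$, then $\beta_{q'}\sigma_q(x)$ is in the unit ball of $A_{q'}$, and Lemma~\ref{lem:berezin} gives
\[
\limsup_{M\to\infty}\|\beta_{q'}\sigma_q(x)-x\|\le2C|q-q'| .
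\]
By symmetry this proves the claim.

Now let $q'\to0$. By \eqref{eq:uniform}, each $\f_\lambda(q')$ converges in the parallel bases. The entries of the limit lie in $A_0$, because the parallel and standard bases differ by a matrix in a compact unitary group. So $\beta_{q'}$ converges to a ucp map $\beta_0$ into $A_0$ with $\|\beta_q-\beta_0\|\le2Cq$. As above, the unit ball of $A_q$ lies within $2Cq$ of that of $A_0$. Conversely, an element of the unit ball of $A_0$ is the value of a continuous section $x$ of norm at most one. Apply the first part to $x(q')$ and let $q'\to0$.
\end{proof}

\section{Perturbations with compact symmetry}\label{sec:perturbation}

In this section $\cD$ is any unital $C^*$-algebra with a continuous action of a compact group $\Gamma$. Subalgebras contain the unit of $\cD$, and $A_1$ denotes the unit ball of $A$. For trivial $\Gamma$ the next theorem is due to Christensen, Sinclair, Smith, White and Winter \cite{CSSWW}. The two lemmas below are their averaging arguments, carried out with invariant data.

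\begin{theorem}\label{thm:perturb}
Let $A,B\subseteq\cD$ be separable nuclear $\Gamma$-invariant $C^*$-subalgebras with $d(A,B)<\gamma:=10^{-6}$. Then there is an equivariant isomorphism $A\to B$ which is a pointwise limit of maps $\Ad u$, with $u$ a unitary in $\cD$.
\end{theorem}

\subsection{Existence and uniqueness of approximate morphisms}

We use Haagerup's theorem \cite[Theorem 3.1]{Haa}, in the form recalled in \cite[\S3]{CSSWW}. For a compact set $X\subseteq A$ and $\delta>0$, there is a finitely supported probability measure $\nu$ on $A_1$ such that
\begin{equation}\label{eq:diagonal}
\Big\|\int a^*a\,d\nu-1\Big\|\le\delta,\qquad
\Big\|\int(xa^*\otimes a-a^*\otimes ax)\,d\nu\Big\|\le\delta\quad(x\in X),
\end{equation}
the second norm being the projective tensor norm. Applying this to $\Gamma X$ and averaging, we may instead take $\nu$ to be $\Gamma$-invariant with compact support. We always do so.

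\begin{lemma}\label{lem:exist}
There are equivariant ucp maps $\phi_n:A\to B$ such that, for all $x,y\in A$,
\[
\|\phi_n(xy)-\phi_n(x)\phi_n(y)\|\to0,\qquad\limsup_n\|\phi_n(x)-x\|\le\tfrac1{20}\|x\| .
\]
\end{lemma}

\begin{proof}
Fix a finite set $X\subseteq A_1$ and $\delta\le10^{-3}$, and choose $\nu$ as in \eqref{eq:diagonal}. Let $X'\subseteq A_1$ be a compact invariant set containing $X$ and the elements $a,a^*a,aa^*$ for $a\in\operatorname{supp}\nu$.

Choose a finite set $Y\subseteq B_1$ such that every point of $X'$ is within $\gamma$ of $Y$. By nuclearity there is a ucp factorization $B\to M_k\to B$ within $\gamma$ of the identity on $Y$. Extend its first map to $\cD$ by Arveson's theorem, restrict the composite to $A$, and average over $\Gamma$. This gives an equivariant ucp map $\psi:A\to B$ with $\|\psi(x)-x\|\le3\gamma$ on $X'$.

Represent $B$ faithfully, write $\psi=V^*\pi(\cdot)V$ by Stinespring's theorem, and put $p=VV^*$. For $a\in\operatorname{supp}\nu$, both $\psi(a^*a)-\psi(a)^*\psi(a)$ and $\psi(aa^*)-\psi(a)\psi(a)^*$ have norm at most $9\gamma$. Hence $\|[p,\pi(a)]\|\le3\sqrt\gamma$. The operator $p_1=\int\pi(a)^*p\pi(a)\,d\nu$ therefore satisfies
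\[
\|p_1-p\|\le0.004,\qquad\|[p_1,\pi(x)]\|\le\delta\quad(x\in X).
\]
Let $p_2$ be its spectral projection for $[\frac12,1]$. Then $\|p_2-p\|\le0.008$, and integrating the resolvent over the circle $|z-1|=\frac12$ gives $\|[p_2,\pi(x)]\|\le3\delta$ on $X$. The operator $V'=p_2V(V^*p_2V)^{-1/2}$ is an isometry with range projection $p_2$, and $\|V'-V\|\le0.02$. So $\phi=V'^*\pi(\cdot)V'$ is ucp, and for $x,y\in X$
\[
\|\phi(x)-x\|\le\tfrac1{20},\qquad\|\phi(xy)-\phi(x)\phi(y)\|\le3\delta .
\]

Each map $x\mapsto V^*p_1^j\pi(x)p_1^kV$ is an integral, against a power of $\nu$, of products of values of $\psi$. It therefore takes values in $B$ and is equivariant. Since $p_2$ is a norm limit of polynomials in $p_1$, the same is true of $\phi$. Now let $X$ increase to a dense subset of $A_1$ and let $\delta\to0$.
\end{proof}

\begin{lemma}\label{lem:unique}
Given a finite set $X\subseteq A_1$ and $\varepsilon>0$, there are a compact set $X'\subseteq A_1$ and $\delta>0$ with the following property. Let $E$ be $A$ or $\cD$, and let $\phi:A\to E$ be an equivariant ucp map with
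\[
\|\phi(a)-a\|\le\tfrac14,\qquad\|\phi(ab)-\phi(a)\phi(b)\|\le\delta\qquad(a,b\in X').
\]
Then there is an invariant unitary $u\in E$ with $\|u\phi(x)u^*-x\|<\varepsilon$ on $X$.
\end{lemma}

\begin{proof}
We may assume $X=X^*$. For $\delta\le\frac14$ choose $\nu$ as in \eqref{eq:diagonal}, and put $X'=X\cup\operatorname{supp}\nu$. The element $s=\int a^*\phi(a)\,d\nu$ of $E$ is invariant. It satisfies $\|s-1\|\le\frac12$ and $\|xs-s\phi(x)\|\le2\delta$ on $X$. Taking adjoints, we see that $s^*s$ commutes with $\phi(x)$ up to $4\delta$. So $u=s|s|^{-1}$ satisfies $\|xu-u\phi(x)\|=O(\delta)$ with an absolute constant, and it suffices to take $\delta$ small.
\end{proof}

\subsection{The intertwining argument}

\begin{proof}[Proof of Theorem~\ref{thm:perturb}]
Let $\phi_n:A\to B$ and $\chi_m:B\to A$ be given by Lemma~\ref{lem:exist}. Its conclusions hold uniformly on compact sets, since the maps are contractive. We claim:

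\smallskip
$(*)$ Let $X\subseteq A$ be finite and $\varepsilon>0$. For all large $n$, every invariant unitary $v\in B$, and all $m$ large in terms of $n$ and $v$, there is an invariant unitary $w\in A$ with $\|w\chi_m(v\phi_n(x)v^*)w^*-x\|<\varepsilon$ on $X$.
\smallskip

For $v=1$, apply Lemma~\ref{lem:unique} to $\chi_m\phi_n$. In general the distance from $\chi_m(v)$ to some invariant unitary $v_m\in A$ tends to zero. So $\chi_m\circ\Ad v-\Ad v_m\circ\chi_m\to0$ pointwise, which reduces us to the case $v=1$. The same claim holds with $A$ and $B$ exchanged.

Using the two claims alternately, choose maps $\Phi_k=\Ad v_k\circ\phi_{n_k}$ and $\Psi_k=\Ad w_k\circ\chi_{m_k}$, with $n_k,m_k\to\infty$, and increasing finite sets $X_k\subseteq A$ and $Y_k\subseteq B$ with dense unions, such that
\begin{align*}
\Phi_k(X_k)&\subseteq Y_k,&\|\Psi_k\Phi_k(x)-x\|&<2^{-k}\quad(x\in X_k),\\
\Psi_k(Y_k)&\subseteq X_{k+1},&\|\Phi_{k+1}\Psi_k(y)-y\|&<2^{-k}\quad(y\in Y_k).
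\end{align*}
The choices are made in the order $X_k,n_k,v_k,Y_k,m_k,w_k$. Then $\|\Phi_{k+1}(x)-\Phi_k(x)\|<2^{1-k}$ on $X_k$, and similarly for $\Psi_k$. So both sequences converge pointwise, and their limits are mutually inverse equivariant $*$-homomorphisms. The last assertion follows from Lemma~\ref{lem:unique} with $E=\cD$, applied to the maps $\phi_{n_k}$.
\end{proof}

\section{Quantum groups are higher-rank graph algebras}\label{sec:iso}

We return to $\cD=\cT^{\otimes l}\otimes C(T)$. Grade $\cT$ by $\deg\mathsf s=1$, and put $\beta_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$. If $x_j\in\cT$ has degree $p_j$, give $x_1\otimes\cdots\otimes x_l\otimes z^\nu$ the bidegree
\[
\Big(w_0\nu-\sum_jp_j\beta_j,\ \nu\Big)\in\bP\times\bP .
\]
This defines a continuous action of $T\times T$ on $\cD$ which does not depend on $q$. By \eqref{eq:soib} and Lemma~\ref{lem:one}(a), the coefficient $u_{ab}$ has bidegree $(\operatorname{wt}a,\operatorname{wt}b)$. So the action restricts to the translation action on $C(K_q)$, it preserves every $A_q^\Cs$, and it makes \eqref{eq:MY} equivariant.

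\begin{theorem}\label{thm:trivial}
For every $\Cs$ there are $T\times T$-equivariant isomorphisms $\theta_q:A_0^\Cs\to A_q^\Cs$, $0\le q<1$, which are point-norm continuous in $q$ and satisfy $\theta_0=\id$. Each $\theta_q$ is a pointwise limit of inner automorphisms of $\cD$.
\end{theorem}

\begin{proof}
We omit $\Cs$. By Proposition~\ref{prop:distance}, we can divide $[0,1)$ into a sequence of consecutive compact intervals $I=[a,b]$ on which $d(A_q,A_a)<\gamma/2$.

Consider the invariant subalgebras $C(I,A_a)$ and $\mathcal A_I$ of $C(I,\cD)$. They are separable and of type I. Let $x$ be in the unit ball of one of them. Near each $q\in I$, it is within $\gamma/2$ of an element of the unit ball of the other, because every element of the unit ball of a fibre extends to a contractive section. A partition of unity then gives $d(C(I,A_a),\mathcal A_I)<\gamma$.

Theorem~\ref{thm:perturb} provides an equivariant isomorphism $\Theta:C(I,A_a)\to\mathcal A_I$ which is a pointwise limit of inner automorphisms of $C(I,\cD)$. In particular $\|\Theta(x)(q)\|=\|x(q)\|$. So $\Theta$ induces equivariant isomorphisms $\Theta_q:A_a\to A_q$, which are point-norm continuous in $q$ and approximately inner in $\cD$. Starting from $\theta_0=\id$, define $\theta_q=\Theta_q\Theta_a^{-1}\theta_a$ for $q\in I$, one interval after another.
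\end{proof}

Taking $\Cs=(\varpi_1,\dots,\varpi_r)$ and composing with \eqref{eq:MY} proves Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:homogeneous}]
Apply Theorem~\ref{thm:trivial} to $(\varpi_i)_{i\notin S}$. By equivariance, the isomorphisms restrict to the subalgebras $C(Y_{S,L,q})$. This proves the first statement.

For the second, choose a primitive element $\vartheta_1\in L$ whose coefficients at all $\varpi_i$, $i\notin S$, are positive. Extend it to a basis of $L$, and add large multiples of $\vartheta_1$ to the other basis elements. This gives a basis $\Cs$ of $L$ consisting of dominant weights. By \eqref{eq:MY}, it remains to show that $C(Y_{S,L,q})=A_q^\Cs$. The inclusion $\supseteq$ is clear.

The left side is the closed span of the elements $f_a^{\lambda*}f_b^\mu$ with $\lambda,\mu\in\bP_S\cap\bP^+$ and $\mu-\lambda\in L$. For large $n$ the weight $\nu=n\sum_j\vartheta_j-\lambda$ is dominant, and both $\nu+\lambda$ and $\nu+\mu$ lie in $\NN\Cs$. Then
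\[
f_a^{\lambda*}f_b^\mu=\sum_c(f_c^\nu f_a^\lambda)^*(f_c^\nu f_b^\mu)\in A_q^\Cs
\]
by \eqref{eq:products}. The final statement is the case $S=\emptyset$, where the weight lattice $L$ of the group contains $2\rho$.
\end{proof}

Note that $\Cs$ need not generate the monoid $L\cap\bP^+$. This matters, because that monoid is not always free, as the example of $PSU(3)$ shows.

\section{Further properties}\label{sec:further}

\subsection{Representations of the crystal limit}

We first note that irreducibility passes between close algebras. Suppose that $A\subseteq B(\mathsf H)$ is irreducible and $d(A,B)<\frac12$. A projection $p$ commuting with $B$ satisfies $\|[p,x]\|\le2d(A,B)<1$ on the unit ball of $A$, and hence on that of $B(\mathsf H)$ by Kaplansky's density theorem. So $p$ is $0$ or $1$, and $B$ is irreducible.

For $w\in W$ choose a subword of $s_{i_1}\cdots s_{i_l}$ which is a reduced word for $w$. For $t\in T$, let $\varrho_{w,t}$ be the representation of $\cD$ which applies $\epsilon$ to the omitted factors and evaluates at $t$. For $q>0$, the restrictions of the $\varrho_{w,t}$ to $C(K_q)$ list its irreducible representations without repetition \cite{Soi}. In type $A$, the following is due to Giri and Pal \cite{GP}.

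\begin{corollary}
The restrictions of the $\varrho_{w,t}$ to $C(K_0)$ list its irreducible representations without repetition.
\end{corollary}

\begin{proof}
A representation does not increase $d$. So the restrictions are irreducible by Proposition~\ref{prop:distance} and the remark above. The isomorphism $\theta_q:C(K_0)\to C(K_q)$ is approximately inner in $\cD$, so it matches the kernels of $\varrho_{w,t}$ in the two algebras. For a type I algebra, an irreducible representation is determined by its kernel.
\end{proof}

\subsection{The inclusion of a torus bundle determines $q$}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We study the conditional expectations from $C(K_q)$ onto $C(Y_{S,q})$.

Write $w_0=w'w''$, where $w''$ is the longest element of the subgroup generated by $S$. Choose the reduced word for $w_0$ accordingly, with $l=l'+l''$. This does not affect the isomorphism class of the inclusion; at $q=0$ this follows from \eqref{eq:MY}. Put $\mathsf H'=(\ell^2)^{\otimes l'}$ and $\mathsf H''=(\ell^2)^{\otimes l''}$. For $j\notin S$, the weight $\varpi_j-w'\varpi_j=\varpi_j-w_0\varpi_j$ involves every simple root, because $K$ is simple. So every simple reflection occurs in the word for $w'$.

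If $i\in S$ and $\lambda\in\bP_S\cap\bP^+$, then $U_i$ fixes $v_\lambda\otimes\ell^2$ pointwise. Applying this to the generators $\f_\lambda$ shows that $C(Y_{S,q})\subseteq\cT^{\otimes l'}\otimes1\otimes C(T)$, and also the following.

\smallskip
$(\dagger)$ Let $y\in C(Y_{S,q})$ and $t\in T$, and let $j\le l'$ satisfy $i_j\in S$. Applying $\epsilon$ to all the factors of $y(t)\in\cT^{\otimes l'}$ except the $j$th gives a scalar.
\smallskip

The gauge-invariant part of $C(Y_{S,q})$ lies in $\cT^{\otimes l'}\otimes1\otimes1$. For $q>0$ it acts irreducibly on $\mathsf H'$ \cite{SD}. Averaging over the gauge action does not increase $d$, so this also holds for $q=0$. Being of type I, this algebra contains $\mathcal K(\mathsf H')\otimes1\otimes1$. In the same way $C(K_q)$ contains $\mathcal K(\mathsf H'\otimes\mathsf H'')\otimes1$.

\smallskip
\emph{Step 1: expectations are slice maps.} Let $\EE:C(K_q)\to C(Y_{S,q})$ be a conditional expectation, let $t\in T$, and let $e_{mn}$ be the matrix units of $\mathcal K(\mathsf H')$. The map $\EE$ sends $e_{00}C(K_q)e_{00}$ into $e_{00}\otimes1\otimes C(T)$. Evaluating at $t$ gives a state on this corner, which we extend to a state $\omega$ on $\cT^{\otimes l''}\otimes C(T)$. From $e_{0m}\EE(x)e_{n0}=\EE(e_{0m}xe_{n0})$ we get
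\begin{equation}\label{eq:slice}
\EE(x)(t)=(\id\otimes\omega)(x),\qquad x\in C(K_q).
\end{equation}

\emph{Step 2: for $q=0$, no expectation is faithful.} Pick $i\in S$. By Lemma~\ref{lem:one}(d), the element $Q=f_1^{\varpi_i*}f_1^{\varpi_i}$ is the elementary tensor with $\mathsf s\mathsf s^*$ in the positions $j$ for which $i_j=i$, and $1$ elsewhere. Write $Q=Q'\otimes Q''$ with $Q'\in\cT^{\otimes l'}$. By \eqref{eq:slice}, $\EE(Q)(t)=\omega(Q'')Q'$. Since $s_i$ occurs in $w'$, property $(\dagger)$ says that $\omega(Q'')\mathsf s\mathsf s^*$ is a scalar. So $\omega(Q'')=0$. This holds for every $t$, so $\EE(Q)=0$, although $Q$ is a non-zero projection.

\smallskip
\emph{Step 3: for $q>0$, the expectation is unique and faithful.} Let $V$ be a module, and let $p_S$ be the projection onto the vectors invariant under all the subgroups $SU_{q_i}(2)$, $i\in S$. Integration over $K^0_{S,q}$ is the expectation $\EE_q$ given by $(\id\otimes\EE_q)(u^V)=u^V(p_S\otimes1)$. It preserves $h$, so it is faithful.

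Let $\EE$ be any expectation. By \eqref{eq:slice},
\[
(\id\otimes\EE)(u^V)(t)=U_{i_1}\cdots U_{i_{l'}}(M\otimes1),\qquad
M=(\id\otimes\omega)(U_{i_{l'+1}}\cdots U_{i_l}U_T).
\]
For $i\in S$, property $(\dagger)$ shows that $U_i(M\otimes1)$ has scalar entries. Applying $\epsilon$, we find $U_i(M\otimes1)=M\otimes1$. The convolution square of the basic representation of $C(SU_{q_i}(2))$ is faithful, since taking the symbol in its second factor gives the Soibelman representation. Hence the range of $M$ is invariant under each $SU_{q_i}(2)$, $i\in S$, in the sense that $p_SM=M$.

Now $p_S$ commutes with $U_T$ and with $U_i$ for $i\in S$, and hence with $M$. So $M=Mp_S$. As $t$ was arbitrary and the entries of $u^V(p_S\otimes1)$ lie in $C(Y_{S,q})$, we conclude that
\[
(\id\otimes\EE)(u^V)=(\id\otimes\EE)\big(u^V(p_S\otimes1)\big)=u^V(p_S\otimes1).
\]
Thus $\EE=\EE_q$.

\smallskip
\emph{Step 4: recovering $q$.} Steps 2 and 3 distinguish $q=0$ from $q>0$. For $q>0$, uniqueness shows that
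\[
\tau(q)=\sup\{\|\EE_q(p)\|:p\in C(K_q)\text{ a projection with }pC(K_q)p\text{ commutative}\}
\]
is an invariant of the inclusion. Let $T_S=T\cap K_S^0$. The formula of Reshetikhin and Yakimov \cite{RY} expresses the Haar state of $K^0_{S,q}$, in its Soibelman representation, as $\operatorname{Tr}(\delta_q\,\cdot)\otimes\int_{T_S}$. Here $\delta_q$ is a diagonal density operator on $\mathsf H''$ with
\[
\|\delta_q\|=\prod_{\alpha>0,\ \alpha\in\mathbb ZS}(1-q^{2(\rho,\alpha)}).
\]
Consequently
\[
\EE_q(x)(t)=\int_{T_S}\big(\id\otimes\operatorname{Tr}(\delta_q\,\cdot)\big)(x(st))\,ds .
\]
If $pC(K_q)p$ is commutative, then every $p(t)$ has rank at most one, by irreducibility. The integrand for $x=p$ is then positive with trace at most $\|\delta_q\|$, so $\|\EE_q(p)\|\le\|\delta_q\|$. Equality holds for $p=e_{00}\otimes e\otimes1$, where $e$ projects onto an eigenvector for the largest eigenvalue of $\delta_q$. Hence $\tau(q)=\|\delta_q\|$. Since $S\ne\emptyset$, this is a strictly decreasing function of $q$.
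\end{proof}

\end{document}
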